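\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Un}[1]{\mathbb{U}(#1)}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title[Ginibre universality and prescribed eigenvalues]{Ginibre universality for sums and submatrices of random matrices with prescribed eigenvalues}
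\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a Haar-distributed unitary matrix, and let $A$ and $B$ be bounded deterministic matrices, which need not be Hermitian or even normal. We prove that at every bulk point the local eigenvalue correlations of $A+UBU^*$ converge to those of the complex Ginibre ensemble, unless one of two explicit algebraic degeneracies occurs. No regularity of the spectra of $A$ and $B$ is assumed, and the model has no Gaussian component. The result is a case of a general theorem on the zeros of $\det(F_1(z)-(I_p\otimes U)F_2(z))$ for matrix polynomials $F_1,F_2$. Further applications concern expectation values of observables in eigenstates, submatrices of random matrices with prescribed complex eigenvalues, and the deformed single ring model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

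Fix numbers $\lambda_1,\dots,\lambda_n$, put $\Lambda=\diag(\lambda_1,\dots,\lambda_n)$, and let $U$ be Haar-distributed in the unitary group $\Un n$. Then $U\Lambda U^*$ models a normal matrix of which only the spectrum is known. For real $\Lambda$, Meckes and Meckes \cite{MM} showed under mild conditions that its low-dimensional marginals are close to those of the Gaussian Unitary Ensemble. This universality of the entries cannot be seen in the eigenvalues, which are not random. One expects it to become visible as soon as the matrix is added to another one, or cut down to a submatrix. For Hermitian sums this was proved by Che and Landon \cite{CL}, under regularity assumptions on the limiting spectra.

Here we solve the corresponding non-Hermitian problem in the bulk. We show that the eigenvalues of $A+UBU^*$, on the scale of their typical spacing, have the same correlations as those of a matrix with independent complex Gaussian entries. The matrices $A$ and $B$ are essentially arbitrary. They may, for example, have only five distinct eigenvalues between them.

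When $\Lambda$ is real and $\Gamma\ge0$, the matrix $U\Lambda U^*-i\Gamma$ is the effective Hamiltonian of an open quantum system with prescribed energy levels, and its eigenvalues are the resonances of the system (see \cite{FS}). Ginibre statistics have been regarded as a signature of dissipative quantum chaos since the work of Grobe, Haake and Sommers \cite{GHS}. Our results establish them for this model when the number of open channels is proportional to $n$.

Non-Hermitian bulk universality is known for matrices with independent entries \cite{TV,MO,DY}, for deformations of the Ginibre ensemble \cite{Zhang,ASS}, and for exactly solvable models such as truncated unitary matrices \cite{ZS}. These proofs rely on a Gaussian component, on comparison with a model that has one, or on an explicit joint density. For $A+UBU^*$, free probability predicts that the global distribution of eigenvalues is a Brown measure, and gives a way to compute it \cite{BL,BSS}. We know of no published result on the local statistics in this generality. The best understood relative is the model $U\Sigma V$, with $V$ an independent copy of $U$. For it one has the single ring theorem \cite{GKZ}, a local law on the optimal scale \cite{BES}, and laws for the deformation $A+U\Sigma V$ \cite{HZ}. These describe the density of eigenvalues, but not their correlations.

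Our proof removes eigenvalues one at a time with a Kac--Rice formula, which leaves a moment of a characteristic polynomial to be computed. This scheme goes back to \cite{EKS,FK}, and was used for all correlation functions by Maltsev and Osman \cite{MO} in the presence of a Gaussian component. We compute the moment with Zirnbauer's color--flavor transformation \cite{Zirnbauer}. Since both $U$ and $U^*$ occur, the resulting saddle points are matrix-valued, and the main difficulty is to show that they dominate globally. For the moments we find a contour on which this reduces to the arithmetic-geometric mean inequality. For the eigenvectors we use operator concavity, in the spirit of the geodesically convex formulations of Brascamp--Lieb inequalities \cite{SVY}. No local law and no bound on least singular values is needed. We do not treat the edge of the spectrum, or orthogonal $U$.

The results are stated in the following subsections, and the proofs begin in Section \ref{S:main}.

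\subsection{Main results}

We write $M_n$ for the complex $n\times n$ matrices and $|A|^2=A^*A$. We put $\tau=\frac1n\tr$, also for matrices whose size is a multiple of $n$, and $\norm A_2=n^{-1/2}\norm A_{HS}$. The notation $A_n\to a$ means that $\sup_n\norm{A_n}_{op}<\infty$ and that the $*$-moments of $A_n\in M_n$ converge to those of an element $a$ of a von Neumann algebra with a faithful tracial state, also called $\tau$. Every bounded sequence has a subsequence which converges in this sense.

Let
\[
G_k(\zeta_1,\dots,\zeta_k)=\det\Bigl[\exp\bigl(\zeta_i\overline{\zeta_j}-\tfrac12|\zeta_i|^2-\tfrac12|\zeta_j|^2\bigr)\Bigr]_{i,j=1}^k .
\]
Random points $z_1,z_2,\ldots\in\C$, depending on $n$, have \emph{Ginibre statistics at $z_0$ with density $\kappa/\pi$} if the rescaled points $\zeta_i=\sqrt{n\kappa}\,(z_i-z_0)$ satisfy, for every $k$ and $R$,
\begin{equation}\label{E:gin}
\sup_\psi\Bigl|\E\sum_{i_1,\dots,i_k\text{ distinct}}\psi(\zeta_{i_1},\dots,\zeta_{i_k})-\frac1{\pi^k}\int_{\C^k}\psi\,G_k\Bigr|\xrightarrow{n\to\infty}0.
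\end{equation}
The supremum is over Borel functions with $|\psi|\le1$ which vanish unless $\max_i|\zeta_i|\le R$.

For $\omega\in\C$ and $\eta>0$ let $\cL_a(\omega,\eta)=\tau\log(|a-\omega|^2+\eta^2)$. We call $z$ a \emph{bulk point} for $(a,b)$ if the function
\begin{equation}\label{E:Psi}
\Psi_z=\cL_a(\omega_1,\eta_1)+\cL_b(\omega_2,\eta_2)-\log\bigl(|\omega_1+\omega_2-z|^2+(\eta_1+\eta_2)^2\bigr)
\end{equation}
of $(\omega_1,\eta_1,\omega_2,\eta_2)$ has a critical point with $\eta_1,\eta_2>0$. Section \ref{S:free} shows that this covers the bulk in the usual sense.

\begin{thm}\label{T:sum}
Let $A_n\to a$ and $B_n\to b$, and let $z_0$ be a bulk point. Suppose that
\begin{enumerate}
\item[(i)] $a$ and $b$ do not both satisfy polynomial equations of degree at most $2$, and
\item[(ii)] there is no circle or line such that $z_0-a$ and $b$ are both normal with spectrum contained in it.
\end{enumerate}
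Then the critical point continues smoothly to $z$ near $z_0$, its critical value $\varphi(z)$ satisfies $\kappa:=\partial\bar\partial\varphi(z_0)>0$, and the eigenvalues of $A_n+UB_nU^*$ have Ginibre statistics at $z_0$ with density $\kappa/\pi$.
\end{thm}

Some such hypotheses are needed. The eigenvalues lie on curves if $A_n$ and $B_n$ are both Hermitian, or if they are both normal with two distinct eigenvalues. For $U\Lambda U^*-i\Gamma$, conditions (i) and (ii) hold at every point as soon as the limiting spectrum of $\Lambda$ has at least three points and that of $\Gamma$ has at least two.

For a concrete case, let $B_n$ be diagonal with entries $-1,0,1$ in equal proportions, and let $A_n$ be diagonal with entries $\pm i/\sqrt2$ in equal proportions. Then $\omega_1=\omega_2=0$, $\eta_1=\frac12$, $\eta_2=1$ is a critical point of $\Psi_0$, so $A_n+UB_nU^*$ has Ginibre statistics at $0$.

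The sum in \eqref{E:gin} has at most $n^k$ terms. By conditioning, $A_n$ may therefore be random and independent of $U$, provided that it is uniformly bounded and its $*$-moments converge with superpolynomially small deviation probabilities. By asymptotic freeness and concentration of measure, this includes sums of any fixed number of independently rotated matrices.

Theorem \ref{T:sum} follows from a more general result, which assumes no limiting distribution. Fix $p\ge1$. On $\C^p\otimes\C^n$ we write $Y$ for $Y\otimes I_n$ when $Y\in M_p$, and $U$ for $I_p\otimes U$. Let $F_1(z),F_2(z)$ be polynomials with coefficients in $M_p\otimes M_n$, and let
\[
f(z)=\det\bigl(F_1(z)-UF_2(z)\bigr).
\]
We write $F=\binom{F_1}{F_2}$ and regard a pair $P=(P_1,P_2)\in M_p\oplus M_p$ as a block diagonal matrix, so that $F^*PF=F_1^*P_1F_1+F_2^*P_2F_2$. Put
\[
\Phi(z,P)=\frac1n\log\det\bigl(F(z)^*PF(z)\bigr)-\log\det(P_1+P_2).
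\]
We say that $F$ is \emph{$K$-regular at $z_0$} if its degree and the operator norms of its Taylor coefficients at $z_0$ are at most $K$, and the following hold at $z_0$.
\begin{enumerate}
\item[(R1)] $F^*F\ge K^{-1}$, and $\Phi(z_0,\cdot)$ has a critical point $P$, among Hermitian pairs, with $K^{-1}\le P_1,P_2\le K$.
\item[(R2)] $\Delta_Y:=F_1^*YF_1-F_2^*YF_2$ satisfies $\norm{\Delta_Y}_2\ge K^{-1}\norm Y_{HS}$ for all Hermitian $Y\in M_p$ (and hence for all $Y\in M_p$).
\item[(R3)] For all $t\in\C$, all traceless $Y\in M_p$ and all $M\in M_{pn}$,
\[
\sum_{j=1,2}\norm{tF_j'+YF_j-F_jM}_2^2\ge K^{-1}\bigl(|t|^2+\norm Y_{HS}^2\bigr).
\]
\end{enumerate}
Condition (R1) says that $z_0$ is in the bulk. Condition (R2) excludes a hidden self-adjointness. Condition (R3) says that the problem does not split into smaller ones, and that it really depends on $z$.

\begin{thm}\label{T:general}
Let $F$ be $K$-regular at $z_0$. Then $P$ continues to a smooth family of critical points $P(z)$, and with $\varphi(z)=\Phi(z,P(z))$ the number $\kappa=\partial\bar\partial\varphi(z_0)$ lies between positive constants depending only on $p$ and $K$. The zeros of $f$ have Ginibre statistics at $z_0$ with density $\kappa/\pi$. For fixed $p,K,k,R$, the convergence in \eqref{E:gin} is uniform in $F$.
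\end{thm}

Theorems \ref{T:sum} and \ref{T:general} are proved in Section \ref{S:main}.

\subsection{Expectation values of observables in eigenstates}

The proof also describes the eigenvectors. With respect to any given observable, all eigenstates with eigenvalues near $z_0$ behave like one explicit mixed state.

\begin{thm}\label{T:states}
In the setting of Theorem \ref{T:sum}, let $\rho_n$ be the density matrix proportional to $(|A_n-\omega_1|^2+\eta_1^2)^{-1}$. For each $\eps>0$ there are $\delta,c>0$ such that the following holds for large $n$ and each Hermitian $O\in M_n$ with $\norm O_{op}\le1$. With probability at least $1-e^{-cn}$, every unit right eigenvector $x$ of $A_n+UB_nU^*$ whose eigenvalue is within $\delta$ of $z_0$ satisfies
\[
|\ip{Ox}{x}-\tr(\rho_nO)|\le\eps .
\]
\end{thm}

The proof is in Section \ref{S:states}.

\subsection{Submatrices}

Small principal submatrices of a Hermitian $U\Lambda U^*$ are compared with Gaussian matrices in \cite{MM}. The next result concerns submatrices of proportional size. It applies, for example, to $U\Lambda U^*$ whenever the limiting distribution of the prescribed eigenvalues is not supported on a line.

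\begin{thm}\label{T:corner}
Let $B_n\to b$ and $r_n/n\to\alpha\in(0,1)$. Suppose that $b-z_0$ is not a complex multiple of a self-adjoint element, and that for $z=z_0$ the function
\[
(\omega,\eta)\mapsto\cL_b(\omega,\eta)-(1-\alpha)\log(|\omega-z|^2+\eta^2)
\]
has a critical point with $\eta>0$. Then the conclusions of Theorem \ref{T:sum} hold for this function and the eigenvalues of the upper-left $r_n\times r_n$ submatrix of $UB_nU^*$.
\end{thm}

The proof is in Section \ref{S:apps}.

\subsection{The deformed single ring model}

When $p=1$, the hypotheses of Theorem \ref{T:general} reduce to a condition on a concave function of one variable.

\begin{thm}\label{T:ring}
Let $(A_n,B_n)\to(a,b)$ jointly. Suppose that $|A_n-z_0|^2+|B_n|^2\ge\delta>0$ for all $n$, that $|a-z_0|\ne|b|$, and that for $z=z_0$ the supremum
\[
\varphi(z)=\sup_{0<t<1}\tau\log\bigl(t|a-z|^2+(1-t)|b|^2\bigr)
\]
is attained. Then $\kappa=\partial\bar\partial\varphi(z_0)>0$, and the eigenvalues of $A_n+UB_n$ have Ginibre statistics at $z_0$ with density $\kappa/\pi$.

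In particular, let $\Sigma_n\to\sigma$ with $\Sigma_n\ge\delta>0$, and let $V$ be an independent copy of $U$. Then $A_n+U\Sigma_nV$ has Ginibre statistics at every $z_0$ such that
\begin{equation}\label{E:ring}
\norm{(a-z_0)^{-1}}_2\norm\sigma_2>1\qquad\text{and}\qquad\norm{a-z_0}_2\norm{\sigma^{-1}}_2>1,
\end{equation}
where the first product may be infinite.
\end{thm}

The inequalities \eqref{E:ring} are those which describe the deformed ring in \cite{HZ}. Theorem \ref{T:ring} is proved in Section \ref{S:apps}.

\subsection{A free probabilistic perspective on the bulk}\label{S:free}

Let $a$ and $b$ be $*$-free. The Brown measure of $a+b$ is the distributional limit of $\frac1\pi\partial\bar\partial\cL_{a+b}(\cdot,\eta)$ as $\eta\to0$. The bulk is usually taken to be the set of $z$ at which the gradient $\nabla\cL_{a+b}(z,\eta)\in\R^3$, the quaternionic Green function, has a finite limit whose $\eta$-component is positive. That component is $2\pi$ times the density at zero of the symmetrized distribution of $|a+b-z|$.

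\begin{prop}\label{T:brown}
Let $a$ and $b$ be $*$-free and nonscalar. If $\nabla\cL_{a+b}(z_0,\eta)$ has a finite limit point with positive $\eta$-component as $\eta\to0$, then $z_0$ is a bulk point. In Theorem \ref{T:sum}, $\kappa/\pi$ is the density at $z_0$ of the Brown measure of $a+b$.
\end{prop}

This is proved in Section \ref{S:brown}.

\section{Proofs of the main results}\label{S:main}

Throughout this section $N=pn$ and $n$ is large. Constants $c,C>0$ depend only on $p$, $K$ and fixed parameters such as $k$ and $R$, and all error terms are uniform in $F$. \emph{Regular} means $K'$-regular for some $K'$ depending only on $p$ and $K$.

We will use the fermionic color--flavor transformation \cite{Zirnbauer} in the following determinantal form.

\begin{thm}\label{T:CF}
For $M,M'\in M_q\otimes M_n$,
\[
\E\det(I-UM)\det(I-M'U^*)=d_n\int_{M_q}\frac{\det(I+QM'Q^*M)}{\det(I_q+QQ^*)^{n+2q}}\,dQ,
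\]
where $dQ$ is Lebesgue measure and $d_n\sim(n/\pi)^{q^2}$ is determined by the case $M=0$.
\end{thm}

To check this form, write each determinant involving $M$ or $M'$ as a trace on the exterior algebra $\bigwedge(\C^q\otimes\C^n)=\bigoplus_\lambda V_{\lambda'}\otimes V_\lambda$. Schur orthogonality reduces the identity to
\[
d_n\int\frac{s_{\lambda'}(QQ^*)\,dQ}{\det(I+QQ^*)^{n+2q}}=\frac{s_{\lambda'}(I_q)^2}{s_\lambda(I_n)},
\]
which is the Selberg-type integral of \cite{FK}.

\subsection{Normalization and the Hessian}

Let $\mathsf E=\mathrm{id}\otimes\tau:M_p\otimes M_n\to M_p$. A pair $P$ is critical exactly when
\[
\mathsf E\bigl(F_j(F^*PF)^{-1}F_j^*\bigr)=(P_1+P_2)^{-1},\qquad j=1,2.
\]
Let $g\in M_p$, and let $h(z)$ be a matrix polynomial of bounded degree, both bounded and boundedly invertible near $z_0$. Replace $F_j$ by $gF_jh$ and $P_j$ by $(g^*)^{-1}P_jg^{-1}$. This preserves regularity, and multiplies $|f|^2$ and $e^{n\Phi}$ by the same factor $|\det g|^{2n}|\det h|^2$. Taking $g=(P_1+P_2)^{1/2}$ and a suitable affine $h$, we can arrange that at $z_0$
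\begin{equation}\label{E:normal}
P_1+P_2=I,\qquad F^*PF=I,\qquad F^*PF'=0,\qquad\mathsf E(F_jF_j^*)=I .
\end{equation}
We then say that $F$ is \emph{normalized} at $z_0$. In this case the maps $\cT_j(M)=\mathsf E(F_jMF_j^*)$ are unital and completely positive. With $\norm G_P=\norm{P^{1/2}G}_2$, we have $\norm{FM}_P=\norm M_2$ and $\norm{YF}_P=\norm Y_{HS}$ for $M\in M_N$ and $Y\in M_p$.

The left side of (R3) is minimized by an $M$ with $\norm M_{op}\le C(|t|+\norm Y_{HS})$. Hence (R2) and (R3) survive bounded perturbations of $F$ and $F'$ which are small in $\norm\cdot_2$ and keep $F^*F\ge c$.

Define a self-adjoint operator $\cH$ on $M_p\oplus M_p$ by $(\cH X)_j=\cT_j(F^*XF)-X_1-X_2$, so that
\[
\ip{\cH X}X=\norm{F^*XF}_2^2-\norm{X_1+X_2}_{HS}^2 .
\]
On Hermitian pairs this is minus the Hessian of $\Phi(z_0,\cdot)$, and $\cH P=0$. Let $\cV_0$ be the space of Hermitian pairs with $\tr(X_1+X_2)=0$. For Hermitian $Y$ put
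\[
\cH_1(Y)=\norm{\Delta_Y}_2^2,\qquad
\cH_2(Y)=-\min\{\ip{\cH X}X: X\text{ Hermitian},\ X_1+X_2=Y\}.
\]
Finally let $\kappa_0=\norm{F'}_P^2$ and $Z_j=\mathsf E(F_j'F_j^*)$. By \eqref{E:normal}, $Z=(Z_1,Z_2)$ is orthogonal to $P$.

\begin{lemma}\label{L:hess}
Let $F$ be regular and normalized at $z_0$.
\begin{enumerate}
\item[(a)] $\cH_2(Y)\ge c\norm Y_{HS}^2$ for traceless $Y$. The form $\ip{\cH X}X$ is uniformly nondegenerate on $\cV_0$.
\item[(b)] On a disc $\Omega$ of radius $c$ about $z_0$ there are critical points $P(z)\in P+\cV_0$ with bounded derivatives, and $F$ is regular at each point of $\Omega$. If $X^0\in\cV_0+i\cV_0$ solves $\cH X^0=Z$, then $\kappa=\kappa_0+\ip Z{X^0}\in[c,C]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $X$ attain the minimum, and let $M=F^*XF$. Minimality gives $\cT_1(M)=\cT_2(M)=:\Gamma$, so $\tau(M^2)=\tr Y\Gamma$. Expanding the square gives $\norm{FM-\Gamma F}_P^2=\tau(M^2)-\tr\Gamma^2$. Therefore
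\[
\cH_2(Y)=\tr Y^2-\tau(M^2)=\norm{Y-\Gamma}_{HS}^2+\norm{FM-\Gamma F}_P^2 .
\]
By (R3) the last term controls the traceless part of $\Gamma$, which proves the bound. On the pairs $(Y,-Y)$ the form equals $\cH_1$, which is uniformly positive by (R2), and the corresponding Schur complement is $-\cH_2$.

(b) Since $\Phi(z,tP)=\Phi(z,P)$, a critical point on $P+\cV_0$ is a critical point. The first assertion thus follows from (a) and the implicit function theorem. Take $z_0=0$. For some bounded $\theta\in\C$, Taylor expansion gives, up to third order terms,
\begin{equation}\label{E:taylor}
\Phi(z,P+X)=\operatorname{Re}(\theta z^2)+\kappa_0|z|^2+\ip{zZ+\bar zZ^*}X-\tfrac12\ip{\cH X}X .
\end{equation}
The critical point is $X=zX^0+\bar z(X^0)^*$, which gives the formula for $\kappa$.

Now let $M=F^*X^0F$, $Y=X_1^0+X_2^0$ and $G=F'+YF-FM$. The equation $\cH X^0=Z$ says that $\mathsf E(G_jF_j^*)=0$, so $G$ is orthogonal to $YF$ for $\norm\cdot_P$. Also $F'$ is orthogonal to $FM$. Hence $\norm G_P^2+\norm Y_{HS}^2=\kappa_0+\norm M_2^2$, that is, $\kappa=\norm G_P^2$. By (R3), $\kappa\ge c$.
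\end{proof}

Fix a basis $(e_i)$ of $\cV_0$ which together with $P$ spans a parallelepiped of volume $1$, and put
\begin{equation}\label{E:J}
J=\bigl|\det[\ip{\cH e_i}{e_j}]\bigr|=\det\cH_1\det\cH_2\in[c,C].
\end{equation}
Here $\det\cH_1$ is computed in an orthonormal basis, and $\det\cH_2$ in a basis of the traceless Hermitian matrices which together with $I$ has volume $1$. The numbers $J$ and $\kappa$ do not depend on the choice of normalization, and are Lipschitz functions of the base point. The function
\[
\widehat f(z)=e^{-n\varphi(z)}|f(z)|^2
\]
is also unchanged by normalization.

\subsection{Moments of the determinant}

Write $V(\xi)=\prod_{i<j}(\xi_j-\xi_i)$ and
\[
\gamma_k=(2\pi)^{k/2}(n/J)^{k^2/2}.
\]
The ratio $G_k/|V|^2$ extends continuously to $\C^k$.

\begin{prop}\label{P:moments}
Let $F$ be regular at $z_0$, and let $w_i=z_0+\xi_i/\sqrt{n\kappa}$ with $|\xi_i|\le R$. Then
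\[
\E\prod_{i=1}^k\widehat f(w_i)=\gamma_k\left(\frac{G_k(\xi)}{|V(\xi)|^2}+o(1)\right).
\]
\end{prop}

\begin{proof}
Take $z_0=0$ and normalize there, so that $n\varphi(w_i)=O(1)$. Let $q=kp$ and $\cF_j=\bigoplus_iF_j(w_i)$. We identify $M_q$ with $M_k\otimes M_p$ and omit tensor products with identity matrices. The matrices $P_1$ and $P_2=I-P_1$ commute; let $m=P_1P_2$.

\emph{The contour.} Apply Theorem \ref{T:CF} with $M=\cF_2\cF_1^{-1}$ and $M'=m^{-1/2}M^*m^{1/2}$. We obtain
\begin{equation}\label{E:contour}
\E\prod_i|f(w_i)|^2=d_n\int\frac{\det(\cF^*T\cF)}{\det(T_1+T_2)^n}\,d\mu,\qquad
T=(m^{1/2}Q^{-1},\,m^{1/2}Q^*),
\end{equation}
where $d\mu=\det(I+QQ^*)^{-2q}dQ$. By continuity this also holds if $\cF_1$ is singular. Put
\[
\beta_1=(I+QQ^*)^{-1/2},\quad\alpha_1=\beta_1Q,\qquad\alpha_2=(I+Q^*Q)^{-1/2},\quad\beta_2=\alpha_2Q^* .
\]
Then $T_j=m^{1/2}\alpha_j^{-1}\beta_j$, $\sum_j\alpha_j^*\alpha_j=\sum_j\beta_j^*\beta_j=I$, and $\alpha_1^*\beta_1=\alpha_2^*\beta_2$. The matrix $\mathsf e=(\alpha_1\ \beta_1)^*(\alpha_1\ \beta_1)$ is a projection of rank $q$ in $\C^{2q}$, and $\mu$ is an invariant measure on the Grassmannian of such projections. Let $\cN$ be the submanifold on which $T=uP$ with $u\in\Un k$, and let $r$ be the distance from $\mathsf e$ to $\cN$.

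\emph{A global bound.} We claim that the integrand in \eqref{E:contour} has modulus at most $Ce^{-cnr^2}$. Let $\Pi$ be the orthogonal projection onto the range of $P^{1/2}\cF$. Then
\[
\det(\cF^*T\cF)=\det(\cF^*P\cF)\det(I-\Pi+P^{-1/2}TP^{-1/2}\Pi),
\]
and the first factor is bounded by \eqref{E:taylor}. Multiply the last matrix on the left by $\alpha(I-P)^{-1/2}$, where $\alpha=(\alpha_1,\alpha_2)$. This multiplier has determinant of modulus $|\det(T_1+T_2)|^{-n}$. So the integrand is bounded by $C|\det\cM|$, where
\[
\cM=\alpha(I-P)^{-1/2}(I-\Pi)+\beta P^{-1/2}\Pi .
\]
Since $\cM$ is bounded and $\log x\le x-1-c(x-1)^2$ on bounded sets,
\begin{equation}\label{E:amgm}
\tfrac1n\log|\det\cM|^2\le\tau(\cM^*\cM-I)-c\norm{\cM^*\cM-I}_2^2 .
\end{equation}

Suppose first that all $w_i=0$. Then $P^{1/2}\cF$ is an isometry, and the diagonal blocks of $\Pi$ satisfy $\mathsf E\Pi_{jj}=P_j$. Hence $\tau(\cM^*\cM)=\sum_j\tr(\alpha_j^*\alpha_j+\beta_j^*\beta_j)=2q$, and the first term in \eqref{E:amgm} vanishes. With $Y=m^{-1/2}\alpha_1^*\beta_1$, two blocks of $\cM^*\cM-I$ are
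\[
\cF^*(\beta^*\beta-P)\cF\qquad\text{and}\qquad(I-\Pi)P^{1/2}Y\cF .
\]
Let $\delta=\norm{\cM^*\cM-I}_2$. Applying (R2) and (R3) to each $p\times p$ block shows that $\beta_1^*\beta_1=P_1+O(\delta)$, and that $Y=u+O(\delta)$ for some $u\in M_k$. The lower right block of $\mathsf e^2=\mathsf e$ reads $Y^*mY=\beta_1^*\beta_1-(\beta_1^*\beta_1)^2$, so $u^*u=I+O(\delta)$. For small $\delta$ we get
\[
T_2=mY(\beta_1^*\beta_1)^{-1}=uP_2+O(\delta).
\]
Thus $r\le C\delta$.

For general $w_i$, the projection $\Pi$ changes by $O(n^{-1/2})$ in operator norm. So $\delta\ge cr-Cn^{-1/2}$, and $\tau(\cM^*\cM-I)$ is an affine function of $\mathsf e$ with coefficients $O(n^{-1/2})$. This function still vanishes on $\cN$, because there $\beta^*\beta=P$ and $\alpha^*\alpha=I-P$. It is therefore at most $Crn^{-1/2}$, and \eqref{E:amgm} proves the claim.

\emph{Laplace's method.} The contour is invariant under $T\mapsto uT$ for $u\in\Un k$. Near $\cN$ we can therefore parametrize it as
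\[
T=u\,g(x)(P+X(x)),\qquad u\in\Un k,\quad x\in\R^d,\quad d=k^2(2p^2-1),
\]
with $g(x)\in M_k$, $X(x)\in M_k\otimes_\R\cV_0$, $g(0)=I$ and $X(0)=0$. In terms of the standard holomorphic volume form on $M_q\oplus M_q$,
\[
d\mu=2^{-q^2}|\det(T_1+T_2)|^{-2q}\,|dT_1\wedge dT_2| .
\]
At $x=0$ this is $2^{-q^2}|\det\Xi|\,du\,dx$. Here $du$ is the Hilbert--Schmidt volume on $\Un k$, and $\Xi$ is the complex $d\times d$ matrix of $X'(0)$ in the product of an orthonormal Hermitian basis of $M_k$ with $(e_i)$.

Let $W=\diag(w_i)$ and $W'=u^*\overline Wu$. Moving $ug(x)$ to the left through $\cF^*$ conjugates $\overline W$, and its determinant cancels against the denominator. As in \eqref{E:taylor}, the integrand is then the exponential of $n$ times
\[
\operatorname{Re}(\theta\tr W^2)+\kappa_0\tr WW'+\tr X(W\otimes Z+W'\otimes Z^*)-\tfrac12\tr(X\cH X)+O(|x|^3+n^{-3/2}).
\]
By Lemma \ref{L:hess}(b), the critical value in $X$ of the quadratic part is
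\[
\sum_i\varphi(w_i)+\kappa\bigl(\tr WW'-\tr W\overline W\bigr)+O(n^{-3/2}).
\]
The Hessian in $x$ has determinant of modulus $|\det\Xi|^2J^{k^2}$. By the global bound its real part is uniformly negative definite, and only $|x|\le n^{-2/5}$ contributes. Evaluating the Gaussian integral in $x$ gives
\begin{equation}\label{E:laplace}
\E\prod_i\widehat f(w_i)=\vartheta\Bigl(\frac n{2\pi}\Bigr)^{q^2}\Bigl(\frac{2\pi}n\Bigr)^{d/2}J^{-k^2/2}
\Bigl(e^{-\sum|\xi_i|^2}\int_{\Un k}e^{\tr\xi u^*\bar\xi u}\,du+o(1)\Bigr),
\end{equation}
where $\xi=\diag(\xi_i)$, and $\vartheta$ has modulus $1$ and does not depend on $\xi$. The left side is nonnegative, so $\vartheta=1+o(1)$. The volume of $\Un k$ is $(2\pi)^{k(k+1)/2}/\prod_{j<k}j!$. By the Harish-Chandra--Itzykson--Zuber formula, the integral in \eqref{E:laplace} therefore equals $(2\pi)^{k(k+1)/2}\det[e^{\xi_i\overline{\xi_j}}]/|V(\xi)|^2$, and the proposition follows.
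\end{proof}

\subsection{Null vectors}

Let $L(z)=F_1(z)-UF_2(z)$. For $v\in\C^N$ put $y_j=F_j(z)v$, and define $\Gamma_j\in M_p$ by $\tr Y\Gamma_j=\ip{Yy_j}{y_j}$ for all $Y\in M_p$. Up to transposition, $\Gamma_j$ is the Gram matrix of the $p$ components of $y_j$ in $\C^n$. So $L(z)v=0$ forces $\Gamma_1=\Gamma_2=:\Gamma$.

We use Hilbert--Schmidt volume on Hermitian matrices. The Gram map sends Lebesgue measure on $\C^N$ to $\sigma_n\det\Gamma^{n-p}d\Gamma$, for a constant $\sigma_n$. Define a measure on the projective space of $\C^N$ by
\[
\nu_z(dv)=e^{n\varphi(z)}\,\E\,\delta(L(z)v)\,dv=e^{n\varphi(z)}\,\frac{\delta(\Gamma_1-\Gamma_2)}{\sigma_n\det\Gamma^{n-p}}\,dv .
\]
Here $dv$ is surface measure on the unit sphere divided by $2\pi$. The delta function is defined by the coarea formula, on the set where $v\mapsto\Gamma_1-\Gamma_2$ is a submersion. That is the set where $\Delta_Yv\ne0$ for all Hermitian $Y\neq0$. Since $\delta(Lv)$ is homogeneous of degree $-2N$, replacing $F$ by $gFh$ only transports $\nu_z$ by $h(z)^{-1}$.

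We write $\E_{z,v}$ for expectation conditional on $Uy_2=y_1$. When $\Gamma$ is invertible, this condition prescribes $U$ on a $p$-dimensional subspace and leaves it Haar-distributed on the orthogonal complement.

\begin{lemma}\label{L:KR}
Almost surely all zeros of $f$ in $\Omega$ are simple. For Borel $\Theta\ge0$,
\[
\E\sum_{z\in\Omega:\,f(z)=0}\Theta(z,\ker L(z),U)=\int_\Omega dz\int\nu_z(dv)\,\E_{z,v}\bigl[e^{-n\varphi(z)}|f'(z)|^2\,\Theta(z,v,U)\bigr].
\]
\end{lemma}

\begin{proof}
Consider the semialgebraic set of triples $(z,[v],U)$ with $z\in\Omega$ and $L(z)v=0$. We first show that two degenerate parts of it have real dimension less than $n^2$, so that they project to null subsets of $\Un n$.

Suppose that $\Gamma$ has rank $s<p$. Then $s\geq1$, since $F$ is injective. Normalize at $z$. Let $Y$ be the projection onto the range of $\Gamma$, and let $M$ be the projection onto $\{v':YFv'=Fv'\}$, a subspace containing $v$. By (R3),
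\[
c\le\norm{YF-FM}_P^2=\norm{YF}_P^2-\norm{FM}_P^2=s-\tau(M).
\]
So for given $z$ and $Y$, the vector $v$ lies in a subspace of dimension at most $(s-c)n$. This part thus has dimension at most $C+2(s-c)n+(n-s)^2<n^2$.

Suppose next that $\Gamma$ is invertible and $\Delta_Yv=0$ for a Hermitian $Y\ne0$. By (R2), $\Delta_Y$ has rank at least $cn$. This part has dimension at most $C+2(N-cn)+(n-p)^2<n^2$.

At the remaining triples, $([v],U)\mapsto L(z)v$ is a submersion. Indeed, varying $U$ produces all directions tangent to the orbit of $y_2$, and the normal directions are measured by $\Gamma_1-\Gamma_2$. These triples therefore form a manifold of dimension $n^2$. At any triple, the real Jacobian of $(z,[v])\mapsto L(z)v$ is $|f'(z)|^2$. So multiple zeros are the critical points of the projection to $\Un n$, and Sard's theorem gives the first claim. The formula follows by integrating $|f'(z)|^2\Theta$ against $\delta(L(z)v)\,dz\,dv\,dU$ in two orders, using the coarea formula.
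\end{proof}

\begin{lemma}\label{L:mass}
Let $F$ be regular and normalized at $z$. The total mass of $\nu_z$ is
\[
\frac{1+o(1)}\pi\sqrt{\frac n{2\pi J}} .
\]
If $\norm M_{op}\le1$ and $v$ is scaled so that $\norm v^2=p$, then for each $\eps>0$ and large $n$,
\[
\nu_z\bigl\{|\ip{Mv}v-\tau(M)|>\eps\bigr\}\le e^{-c(\eps)n}.
\]
\end{lemma}

\begin{proof}
\emph{Gaussian densities.} For $D>0$ in $M_N$, let $\E_D$ refer to a centered complex Gaussian vector $v$ with covariance $(nD)^{-1}$. By (R2) and boundedness, $\Delta_Y$ has at least $cn$ singular values larger than $c\norm Y_{HS}$. Hence
\begin{equation}\label{E:cf}
\bigl|\E_De^{i\tr Y(\Gamma_1-\Gamma_2)}\bigr|=\bigl|\det\bigl(I-\tfrac inD^{-1}\Delta_Y\bigr)\bigr|^{-1}
\le\Bigl(1+\frac{c\norm Y_{HS}^2}{n^2\norm D_{op}^2}\Bigr)^{-cn}.
\end{equation}
So $\Gamma_1-\Gamma_2$ has a continuous density, bounded by $(Cn\norm D_{op})^{p^2}$.

The value of this density at $0$ is $\E_D\delta(\Gamma_1-\Gamma_2)$ in the coarea sense, because no mass accumulates at infinity or near the critical points. For the first, apply the density bound with $D/2$ in place of $D$. For the second, fix $n$ and a unit $Y$, and weight the Gaussian measure by $\exp(-\norm{\Delta_Yv}^2/t^2)$. The same bound shows that the weighted density is $O(t^{cn-2p^2})$ as $t\to0$. Now sum over a $t$-net of unit $Y$, which has $O(t^{-p^2})$ elements.

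\emph{A mixture formula.} For $S>0$ in $M_p$, let $\Phi_*(S)$ be the maximum of $\Phi(z,X)$ over Hermitian pairs with $X_1+X_2=S$ and $F^*XF>0$. This set contains $(S/2,S/2)$. It is bounded by (R2), because $\tau(F^*XF)=\tr S$. Let $X(S)$ be the maximizer and $D(S)=F^*X(S)F$. Maximality says that
\begin{equation}\label{E:centered}
\cT_1(D(S)^{-1})=\cT_2(D(S)^{-1}),
\end{equation}
so $\Gamma_1-\Gamma_2$ has mean zero under $\E_{D(S)}$.

We have $\int_{S>0}\det S^{n-2p}e^{-n\tr S\Gamma}dS=b_n\det\Gamma^{p-n}$ for a constant $b_n$. Since
\[
\sigma_n\int_{\Gamma>0}\det\Gamma^{n-p}e^{-n\tr\Gamma}d\Gamma=(\pi/n)^N,
\]
Laplace's method gives $\sigma_nb_n\sim(\pi/n)^N$. Insert the first integral into $\nu_z$, and exchange the radial integration in $S$ for the radial integration in $v$. On $\Gamma_1=\Gamma_2$ we have $\tr S\Gamma=\ip{D(S)v}v$. For $\psi\geq0$ on projective space this yields
\begin{equation}\label{E:mixture}
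\int\psi\,d\nu_z=\frac{1+o(1)}\pi\int_{S>0,\ \tr S=p}\det S^{-2p}\,e^{-n\Phi_*(S)}\,\E_{D(S)}\bigl[\psi\,\delta(\Gamma_1-\Gamma_2)\bigr]\,dS .
\end{equation}
The volume on $\{\tr S=p\}$ is normalized as for $\det\cH_2$ in \eqref{E:J}. We will see that the right side is finite for $\psi=1$, so singular $\Gamma$ do not contribute.

\emph{A global bound.} The function $\Phi_*$ is scale invariant. Let $r(S)$ be the Hilbert--Schmidt norm of the traceless part of $\log S$. By Lemma \ref{L:hess} and concavity of $\log\det$, for small traceless $Y$ we have
\[
X(I+Y)=P+O(\norm Y),\qquad\Phi_*(I+Y)=\tfrac12\cH_2(Y)+O(\norm Y^3).
\]
So for some $r_0\ge c$, the condition $r(S)\le r_0$ implies $X(S)>0$ and $\Phi_*(S)\ge cr(S)^2$.

Suppose that $r(S)>r_0$. Let $M=D(S)^{-1}$, and let $\Gamma$ be the common value in \eqref{E:centered}, so that $\tr S\Gamma=p$. The function
\[
\chi(t)=\tr S^t\Gamma^t-p-t\log\det S-t\,\tau(\log M)
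\]
is convex, because its first term is a positive combination of exponentials. Also $\chi(0)=0$ and $\chi(1)=\Phi_*(S)$. Take $t=r_0/r(S)$. Since $x^t$ is operator concave and $\cT_j$ is unital and positive, the Choi--Davis inequality \cite{Bhatia} gives $\cT_j(M^t)\le\Gamma^t$. As $X(S^t)>0$,
\[
\tr S^t\Gamma^t\ge\sum_j\tr X_j(S^t)\cT_j(M^t)=\tau\bigl(D(S^t)M^t\bigr)\ge p+\tau\log D(S^t)+t\,\tau(\log M).
\]
Thus $t\Phi_*(S)\ge\chi(t)\ge\Phi_*(S^t)\ge cr_0^2$. In all cases, then,
\begin{equation}\label{E:growth}
\Phi_*(S)\ge c\min\{r(S)^2,r(S)\}.
\end{equation}

\emph{Conclusion.} On $\{\tr S=p\}$ we have $\det S^{-2p}\le e^{Cr(S)}$ and $\norm{D(S)}_{op}\le\tr D(S)=N$. By \eqref{E:cf} and \eqref{E:growth}, the region $r(S)\ge t$ contributes at most $e^{-c(t)n}$ to \eqref{E:mixture} when $\psi\le1$. Near $S=I$, \eqref{E:cf} bounds the density at $0$ by $Cn^{p^2/2}$. Fourier inversion and dominated convergence show that it is $(1+o(1))(n/2\pi)^{p^2/2}(\det\cH_1)^{-1/2}$ as $S\to I$ and $n\to\infty$. The integral over $S$ contributes $(1+o(1))(2\pi/n)^{(p^2-1)/2}(\det\cH_2)^{-1/2}$. This gives the total mass.

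For the last claim we may take $M$ Hermitian, and discard all $S$ except those with $\norm{D(S)-I}_{op}\le c\eps$. For small real $t$, the density bound for $D(S)-tM$ gives
\[
\E_{D(S)}\bigl[e^{nt\ip{Mv}v}\delta(\Gamma_1-\Gamma_2)\bigr]\le n^C\exp\bigl(nt\,\tau(D(S)^{-1}M)+Cnt^2\bigr).
\]
The claim follows from Markov's inequality, applied to both $M$ and $I$.
\end{proof}

The next estimate lets us discard the exponentially rare vectors.

\begin{lemma}\label{L:crude}
Let $F$ be regular at $z$, let $\Gamma_1=\Gamma_2$ be invertible, and let $|w_i-z|\le Rn^{-1/2}$ for $1\le i\le l$. Then
\[
\E_{z,v}\Bigl[e^{-n\varphi(z)}|f'(z)|^2\prod_{i=1}^l\widehat f(w_i)\Bigr]\le n^C .
\]
\end{lemma}

\begin{proof}
Normalize at $z$, and let $h(U)\ge0$ be the quantity in brackets. By Cauchy's formula on a circle of radius $n^{-1/2}$ and Proposition \ref{P:moments}, $\E h\le n^C$.

Both $f(w)$ and $f'(z)$ are linear combinations of minors of $I_p\otimes U$. Hence $h$ is a sum of matrix coefficients of irreducible representations of $\Un n$ whose highest weights have entries bounded in modulus by $(l+1)p$. The conditional expectation is a value of the average $\bar h$ of $h$ over cosets of a subgroup conjugate to $\Un{n-p}$. By the branching rule, this average retains only highest weights with at most $2p$ nonzero entries. There are boundedly many of these, each of dimension at most $n^C$. Thus $\bar h$ is reproduced by convolution with a sum $\sum(\dim\lambda)\chi_\lambda$ of characters which is bounded by $n^C$. Since $\bar h\ge0$, we get $\bar h\le n^C\E h$.
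\end{proof}

\subsection{Removing a zero}

Let $F$ be regular and normalized at $z$. Call $v$, scaled so that $\norm v^2=p$, \emph{$\eps$-typical} if $\Gamma_1=\Gamma_2$ and $|\ip{Mv}v-\tau(M)|\le\eps$ for each of the matrices
\[
M=F_i^*YF_i,\quad F_i^*YF_i',\quad F_i^*YF_iF_j^*Y'F_j,\quad F'^*PF',
\]
where $i,j\in\{1,2\}$ and $Y,Y'$ are matrix units of $M_p$. By Lemma \ref{L:mass}, the other vectors have exponentially small $\nu_z$-measure.

\begin{lemma}\label{L:reduce}
Let $v$ be $\eps$-typical, with $\eps\le c$. There is a pair $F^\flat$, with $n$ replaced by $n-p$, which is regular at $z$ and has the following properties. First, $J^\flat=J+o(1)$ and $\kappa^\flat=\kappa+o(1)$. Second, conditionally on $L(z)v=0$, let $f^\flat$ be formed with the remaining Haar matrix $U^\flat\in\Un{n-p}$. Then near $z$ the zeros of $f^\flat$ are those of $f(w)/(w-z)$, and for $|w-z|\le Rn^{-1/2}$,
\[
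\widehat f(w)=\bigl(J\kappa+O(\eps)+o(1)\bigr)\,|w-z|^2\,\widehat{f^\flat}(w),
\]
with nonrandom error terms.
\end{lemma}

\begin{proof}
Let $\pi_v=vv^*/p$, and put
\[
\widetilde F(w)=F(w)(I-\pi_v)+\Bigl(F(z)+\frac{F(w)-F(z)}{w-z}\Bigr)\pi_v .
\]
If $L(z)v=0$, then $\det(\widetilde F_1(w)-U\widetilde F_2(w))=f(w)/(w-z)$. The maps $\cI_j:M_p\to\C^N$, $\cI_jY=Y\Gamma^{-1/2}y_j$, are isometries with $U\cI_2=\cI_1$. The range of $\cI_j$ is $\C^p$ tensored with the span of the components of $y_j$. Identify its orthogonal complement with $\C^p\otimes\C^{n-p}$, and let $F_j^\perp$ be the corresponding component of $\widetilde F_j$. Then $\widetilde F_1-U\widetilde F_2$ has the block rows
\[
\cR(w)=\cI_1^*\widetilde F_1(w)-\cI_2^*\widetilde F_2(w)\qquad\text{and}\qquad F_1^\perp(w)-U^\flat F_2^\perp(w).
\]
The first consists of $p^2$ nonrandom rows, which we will eliminate.

\emph{A determinant at $w=z$.} Let $\cI=\cI_1\oplus\cI_2$, $\cX=\cI^*\widetilde F$, $\widetilde D=\widetilde F^*P\widetilde F$ and $D^\perp=(F^\perp)^*PF^\perp$. On $\ker\cR$ we have $\cX_1=\cX_2$, so there the form $D^\perp=\widetilde D-\cX^*P\cX$ agrees with $\widetilde D-\cX_1^*\cX_1$. With $\mathcal S=\left(\begin{smallmatrix}I&I\\I&I\end{smallmatrix}\right)$ on $M_p\oplus M_p$, row and column operations give
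\[
\mathcal D:=\left|\det\begin{pmatrix}D^\perp&\cR^*\\\cR&0\end{pmatrix}\right|
=\left|\det\begin{pmatrix}\widetilde D&\cX^*\\\cX&\mathcal S\end{pmatrix}\right|
=\det\widetilde D\;\bigl|\det(\cX\widetilde D^{-1}\cX^*-\mathcal S)\bigr| .
\]
Now $\widetilde F(z)=F+F'\pi_v$. Write $\one=(I,I)\in M_p\oplus M_p$. By \eqref{E:normal} and typicality, $\widetilde D=I+(\kappa_0/p+O(\eps))\pi_v$, and up to errors $O(\eps)$,
\[
\cI^*FF^*\cI-\mathcal S=\cH,\qquad\cI^*Fv=\one,\qquad\cI^*F'v=Z .
\]
Therefore
\[
\mathcal D=\frac{p+\kappa_0}p\left|\det\Bigl(\cH-\frac{\one\one^*}p+\frac{(\one+Z)(\one+Z)^*}{p+\kappa_0}\Bigr)\right|+O(\eps).
\]
Using the basis $(P,e_i)$ we find $|\det(\cH-\one\one^*/p)|=pJ$. Moreover, by Lemma \ref{L:hess}(b),
\[
(\cH-\one\one^*/p)(X^0-P)=\one+Z,\qquad\ip{X^0-P}{\one+Z}=\kappa-\kappa_0-p .
\]
The formula for the determinant of a rank one perturbation now gives
\begin{equation}\label{E:D}
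\mathcal D=J\kappa+O(\eps)\ge c .
\end{equation}

\emph{The reduced pair.} By \eqref{E:D}, $\cR(z)$ is surjective. Let $\iota$ and $\iota'$ be isometries onto its kernel and the orthogonal complement. Then $\mathcal D=\det(\cR\cR^*)\det(\iota^*D^\perp\iota)$. Both matrices on the right are bounded, and both differ from the identity by a matrix of bounded rank. So \eqref{E:D} shows that both have bounded inverses. Define
\[
F^\flat(w)=F^\perp(w)\bigl(\iota-\iota'(\cR(w)\iota')^{-1}\cR(w)\iota\bigr).
\]
This is bounded for $|w-z|\le c$, it satisfies $(F^\flat)^*F^\flat\ge c$ there, and
\begin{equation}\label{E:factor}
|f(w)|=|w-z|\,|\det(\cR(w)\iota')|\,|f^\flat(w)| .
\end{equation}Its entries are rational, with the common denominator $\det(\cR(w)\iota')$ of bounded degree. Clearing this denominator affects neither $\widehat{f^\flat}$ nor regularity, so we may treat $F^\flat$ as a polynomial.

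After unitary changes of basis and padding with zeros, $F^\flat$ and its derivative differ from those of $F$ by bounded matrices of bounded rank. So (R2) and (R3) persist. For the same reason, $(n-p)\Phi^\flat-n\Phi$ and its derivatives of each fixed order are bounded near $(z,P)$. By Lemma \ref{L:hess} and the implicit function theorem, $\Phi^\flat(w,\cdot)$ has a critical point $P(w)+O(1/n)$. Hence $F^\flat$ is regular, $J^\flat=J+o(1)$ and $\kappa^\flat=\kappa+o(1)$. Furthermore,
\[
(n-p)\varphi^\flat(w)-n\varphi(w)=\log\det(\iota^*D^\perp\iota)+O(|w-z|+1/n).
\]
Together with \eqref{E:D} and \eqref{E:factor}, this proves the lemma.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{T:general}]
The claims about $\varphi$ and $\kappa$ are contained in Lemma \ref{L:hess}. Let $\psi$ be as in \eqref{E:gin}, and write $\sum\psi$ for its sum over $k$-tuples of distinct rescaled zeros. We prove by induction on $k$ that for every $l\ge0$, with $w_i=z_0+\xi_i/\sqrt{n\kappa}$ and $|\xi_i|\le R$,
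\begin{equation}\label{E:ind}
\E\Bigl[\prod_{i=1}^l\widehat f(w_i)\sum\psi\Bigr]
=\gamma_l\left(\frac1{\pi^k}\int_{\C^k}\psi(\zeta)\frac{G_{k+l}(\zeta,\xi)}{|V(\xi)|^2}\,d\zeta+o(1)\right),
\end{equation}
uniformly in $\psi$ and $\xi$. The induction hypothesis covers all $K$ and $R$. The case $l=0$ is the theorem, and the case $k=0$ is Proposition \ref{P:moments}.

For $k\ge1$, apply Lemma \ref{L:KR} to the first zero $z=z_0+\zeta_1/\sqrt{n\kappa}$, and normalize at $z$. Since $f$ has at most $Cn$ zeros, Lemmas \ref{L:mass} and \ref{L:crude} show that vectors which are not $\eps$-typical make an exponentially small contribution. For typical $v$, Lemma \ref{L:reduce} gives
\[
e^{-n\varphi(z)}|f'(z)|^2\prod_i\widehat f(w_i)
=\bigl(1+O(\eps)+o(1)\bigr)\,J\kappa\Bigl(\frac Jn\Bigr)^l\;\widehat{f^\flat}(z)\prod_i|\xi_i-\zeta_1|^2\,\widehat{f^\flat}(w_i),
\]
and the other zeros of $f$ in the window are those of $f^\flat$.

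The pair $F^\flat$ is regular at $z$, and hence at $z_0$. Apply \eqref{E:ind} to it, with $(k-1,l+1)$ in place of $(k,l)$. The change of scale from $n\kappa$ to $(n-p)\kappa^\flat$ only affects the $o(1)$, because the limiting density is continuous. The factors $|\xi_i-\zeta_1|^2$ turn $|V(\zeta_1,\xi)|^{-2}$ into $|V(\xi)|^{-2}$. Integrating over $v$ and $z$ therefore produces the integral in \eqref{E:ind}. Its coefficient is
\[
\frac1{n\kappa}\cdot\frac1\pi\sqrt{\frac n{2\pi J}}\cdot J\kappa\Bigl(\frac Jn\Bigr)^l\cdot\frac{\gamma_{l+1}}{\pi^{k-1}}=\frac{\gamma_l}{\pi^k},
\]
and the error is $\gamma_l(O(\eps)+o(1))$. Let $n\to\infty$ and then $\eps\to0$.
\end{proof}

In applications, regularity can be checked in the limit.

\begin{lemma}\label{L:limit}
Let $F^{(n)}$ have bounded degree and satisfy $(F^{(n)})^*F^{(n)}\ge\delta>0$ at $z_0$. Suppose that the $n\times n$ blocks of its coefficients converge jointly, to those of a pair $F$ over a tracial algebra $\mathcal A$. Suppose that for $F$ at $z_0$:
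\begin{enumerate}
\item[(a)] $\Phi$, with $(\tr\otimes\tau)\log$ in place of $\frac1n\log\det$, has a positive definite critical point;
\item[(b)] $\Delta_Y\ne0$ for Hermitian $Y\ne0$;
\item[(c)] $tF'+YF=FM$, with $Y$ traceless and $M\in M_p(\mathcal A)$, forces $t=0$ and $Y=0$.
\end{enumerate}
Then the critical point continues smoothly, $\kappa=\partial\bar\partial\varphi(z_0)>0$, and the zeros of $f^{(n)}$ have Ginibre statistics at $z_0$ with density $\kappa/\pi$.
\end{lemma}

\begin{proof}
After minimizing over $M$, conditions (R2) and (R3) assert the positivity of quadratic forms on fixed finite-dimensional spaces. These forms converge, and their limits are positive definite by (b) and (c). The proof of Lemma \ref{L:hess} applies over $\mathcal A$ without change, so the limiting critical point is nondegenerate up to scale and $\kappa>0$. Near this point $\Phi^{(n)}\to\Phi$ with all derivatives. Hence $F^{(n)}$ is $K$-regular for some $K$ and all large $n$, and $\kappa^{(n)}\to\kappa$. Now apply Theorem \ref{T:general}.
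\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sum}]
Take $p=2$ and
\[
F_1=\begin{pmatrix}I&0\\z-A_n&0\end{pmatrix},\qquad F_2=\begin{pmatrix}0&I\\0&B_n\end{pmatrix}.
\]
Then $F^*F\ge I$ and $f(z)=\det U\det(z-A_n-UB_nU^*)$. By passing to subsequences we may assume that $(A_n,B_n)$ converges jointly. We check the conditions of Lemma \ref{L:limit}.

Positive definite pairs $P$ can be parametrized by $c_j,\eta_j>0$ and $\omega_j\in\C$ so that
\begin{equation}\label{E:param}
F^*PF=c_1\bigl(|a-\omega_1|^2+\eta_1^2\bigr)\oplus c_2\bigl(|b-\omega_2|^2+\eta_2^2\bigr).
\end{equation}
In these coordinates,
\[
\Phi=\cL_a(\omega_1,\eta_1)+\cL_b(\omega_2,\eta_2)-\log\Bigl(|\omega_1+\omega_2-z|^2+\eta_1^2+\eta_2^2+\frac{c_1}{c_2}\eta_1^2+\frac{c_2}{c_1}\eta_2^2\Bigr).
\]
As a function of $c_1/c_2$ this has a nondegenerate critical point at $\eta_2/\eta_1$, where it equals $\Psi_z$. This gives (a).

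If $\Delta_Y=0$, then $Y_{11}+Y_{12}x+Y_{21}x^*+Y_{22}x^*x=0$ for both $x=z_0-a$ and $x=b$. Isometries in a tracial algebra are unitary. So for Hermitian $Y\ne0$ this makes both elements normal, with spectra on a common circle or line, contrary to (ii). This gives (b).

Finally, suppose that $tF'+YF=FM$. Multiply the two components on the left by $(z_0-a,\,-1)$ and $(b,\,-1)$, which annihilate $F_1$ and $F_2$ respectively. With
\[
q(x)=Y_{12}x^2+(Y_{11}-Y_{22})x-Y_{21},
\]
we get $q(z_0-a)=t$ and $q(b)=0$. By (i), $q$ is constant. Hence $q=0$ and $t=0$, and the traceless matrix $Y$ vanishes. This gives (c).
\end{proof}

\section{Eigenstates: proof of Theorem \ref{T:states}}\label{S:states}

\begin{proof}[Proof of Theorem \ref{T:states}]
Use the pair $F$ from the proof of Theorem \ref{T:sum}. The null vectors of $L(z)$ are the vectors $(x,U^*x)$, where $x$ is an eigenvector with eigenvalue $z$. With $D=F(z)^*P(z)F(z)$, normalization at $z$ turns such a vector into $v=D^{1/2}(x,U^*x)$. Let
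\[
M_O=D^{-1/2}(O\oplus0)D^{-1/2},\qquad\text{so that}\qquad\frac{\ip{Ox}x}{\norm x^2}=\frac{\ip{M_Ov}v}{\ip{M_Iv}v}.
\]
We have $\tau(M_I)\ge c$. By \eqref{E:param}, $\tau(M_O)/\tau(M_I)$ is within $\eps/2$ of $\tr\rho_nO$ if $|z-z_0|\le\delta$, with $\delta$ small and $n$ large. Lemma \ref{L:mass}, applied to $M_O$ and $M_I$, shows that the vectors which violate the conclusion have exponentially small $\nu_z$-measure, uniformly in such $z$. By Lemma \ref{L:KR}, and Lemma \ref{L:crude} with $l=0$, the expected number of offending eigenvalues is at most $e^{-cn}$.
\end{proof}

\section{Submatrices and the deformed ring: proofs of Theorems \ref{T:corner} and \ref{T:ring}}\label{S:apps}

\begin{proof}[Proof of Theorem \ref{T:corner}]
Let $E_n$ be the projection onto the first $r_n$ coordinates. Passing to subsequences, assume that $(E_n,B_n)\to(e,b)$. Take
\[
F_1=\begin{pmatrix}E_n&0\\I-E_n&0\end{pmatrix},\qquad F_2=\begin{pmatrix}0&I\\0&B_n-z\end{pmatrix}.
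\]
Then $F^*F\ge I$, and $f$ is $\pm\det U$ times the characteristic polynomial of the submatrix. We again use Lemma \ref{L:limit}.

Write $u=\omega-z$ and $s=|u|^2+\eta^2$, and let
\[
P_2=\begin{pmatrix}s&-\bar u\\-u&1\end{pmatrix},\qquad
P_1=\begin{pmatrix}\frac\alpha{1-\alpha}s&\bar u\\u&\frac{1-\alpha}\alpha\end{pmatrix}.
\]
Up to scale, every positive definite $P_2$ has this form. The displayed $P_1$ is positive definite, and is critical for $\Phi$ with $P_2$ fixed. At this pair, $\Phi$ differs by a constant from the function in the theorem. This gives (a).

If $\Delta_Y=0$ for a Hermitian $Y$, then $Y_{11}=Y_{22}=0$ and $Y_{12}(b-z_0)$ is skew-adjoint. Hence $Y=0$, which gives (b).

If $tF'+YF=FM$, multiply the first component on the left by $(1-e,\,-e)$. This shows that $Y$ is diagonal. Multiplying the second by $(b-z_0,\,-1)$ then gives $t+(Y_{11}-Y_{22})(b-z_0)=0$. The hypothesis implies that $b$ is not scalar, so (c) holds.
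\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ring}]
Take $p=1$, $F_1=z-A_n$ and $F_2=B_n$. For $P=(t,1-t)$, $\Phi$ is the concave function in the theorem. So conditions (a) and (b) of Lemma \ref{L:limit} hold by hypothesis. If (c) failed, there would be an $M$ with $(z_0-a)M=1$ and $bM=0$. In a tracial algebra such an $M$ is invertible, so $b=0$. But then the supremum would not be attained.

For the second statement, condition on $V$ and take $B_n=\Sigma_nV$. In the limit, $|b|$ is free from $a$ and is distributed as $\sigma$. The one-sided derivatives of $\Phi$ at $t=0$ and $t=1$ are therefore
\[
\norm{a-z_0}_2^2\norm{\sigma^{-1}}_2^2-1>0\qquad\text{and}\qquad1-\norm{(a-z_0)^{-1}}_2^2\norm\sigma_2^2<0 .
\]
So the supremum is attained, and $|a-z_0|\ne|b|$. Each joint $*$-moment of $(A_n,B_n)$ deviates from its limit by a fixed amount with probability at most $e^{-cn^2}$, by concentration of measure on $\Un n$. Since the sum in \eqref{E:gin} has at most $n^k$ terms, we may average over $V$.
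\end{proof}

\section{The bulk: proof of Proposition \ref{T:brown}}\label{S:brown}

We use the subordination theorem of Belinschi, Mai and Speicher \cite[Theorem 2.2]{BMS}. Let $x,y$ be self-adjoint and free over $M_2$, with $M_2$-valued Cauchy transforms $\mathcal G_x,\mathcal G_y$. The theorem states that for $\mathbf z\in M_2$ with positive definite imaginary part, there is a unique pair $\mathbf w_1,\mathbf w_2$ with positive definite imaginary parts such that
\[
\mathcal G_x(\mathbf w_1)=\mathcal G_y(\mathbf w_2)=(\mathbf w_1+\mathbf w_2-\mathbf z)^{-1}.
\]
The common value is $\mathcal G_{x+y}(\mathbf z)$, and the pair is the limit of the associated fixed point iteration from any starting point.

\begin{proof}[Proof of Proposition \ref{T:brown}]
Apply this to $\left(\begin{smallmatrix}0&a\\a^*&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&b\\b^*&0\end{smallmatrix}\right)$. Identify $(\omega,\eta)\in\R^3$ with $\left(\begin{smallmatrix}i\eta&\omega\\\bar\omega&i\eta\end{smallmatrix}\right)$. The iteration preserves this form, and for $\mathbf z=(z,\eta)$ the equations become
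\begin{equation}\label{E:sub}
\nabla\cL_{a+b}(\mathbf z)=\nabla\cL_a(\mathbf w_1)=\nabla\cL_b(\mathbf w_2)=\frac{2\mathbf s}{|\mathbf s|^2},\qquad\mathbf s=\mathbf w_1+\mathbf w_2-\mathbf z,
\end{equation}
where $\mathbf w_j=(\omega_j,\eta_j)$. For $\eta=0$, the last two equalities are the critical point equations of $\Psi_z$.

Let $\eta\to0$ along a sequence as in the hypothesis. The $\mathbf w_j$ stay bounded, because $\nabla\cL_a$ and $\nabla\cL_b$ vanish at infinity. Pass to a limit. Then $\eta_1+\eta_2>0$, so we may assume $\eta_1>0$. With $r=(|a-\omega_1|^2+\eta_1^2)^{-1}$, the Cauchy--Schwarz inequality gives
\[
|\mathbf s|^{-2}=|\tau((a-\omega_1)r)|^2+\eta_1^2\tau(r)^2<\tau\bigl(r(|a-\omega_1|^2+\eta_1^2)r\bigr)=\tau(r).
\]
The inequality is strict because $a$ is not scalar. Hence $\eta_1+\eta_2=|\mathbf s|^2\eta_1\tau(r)>\eta_1$. So $\eta_2>0$ as well, and $z_0$ is a bulk point.

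Under the hypotheses of Theorem \ref{T:sum}, the critical point of $\Psi_{z_0}$ is nondegenerate, by Lemma \ref{L:hess}(a). The last two equalities in \eqref{E:sub} therefore have a smooth solution for $(z,\eta)$ near $(z_0,0)$. For $\eta>0$ this is the subordination pair, by uniqueness. It follows from \eqref{E:sub} that $\nabla_z\cL_{a+b}(z,\eta)\to\nabla\varphi(z)$ uniformly near $z_0$ as $\eta\to0$. So the Brown measure has density $\frac1\pi\partial\bar\partial\varphi$ there.
\end{proof}

\end{document}
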